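\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}{Definition}
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\F}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title[Leibniz rule for diffusion operators]
{Higher order Leibniz rule and Calder\'on commutators for arbitrary diffusion operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Calder\'on commutators of all orders are shown to be bounded on $L^p$, $1<p<\infty$, for the square root of every symmetric diffusion operator. No doubling property, Poincar\'e inequality, curvature bound or ellipticity is assumed, and the constants depend only on $p$ and the order.
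\end{abstract}

\maketitle

\section{Introduction}

Energy estimates for nonlocal equations rest on a comparison of $D^s(fg)$, where $D=(-\Delta)^{1/2}$, with the terms that a local Leibniz rule would produce. After the work of Kato and Ponce \cite{KP} and of Kenig, Ponce, and Vega \cite{KPV}, correction terms of every order were found by Fujiwara, Georgiev, and Ozawa \cite{FGO} and by Li \cite{Li}. The starting point of \cite{FGO} is the estimate
\begin{equation}\label{eq:FGO}
\|[D^s,f]g\|_{L^p}\le C\|Df\|_{L^{p_1}}\|D^{s-1}g\|_{L^{p_2}}
\end{equation}
for $f$ of lower frequency than $g$. Its prototype is Calder\'on's inequality \cite{C65}
\begin{equation}\label{eq:Cal}
\|D(fg)-fDg\|_{L^p}\le C\|\nabla f\|_{L^\infty}\|g\|_{L^p},\qquad 1<p<\infty,
\end{equation}
in which the whole derivative is moved to $f$. The higher order form of \eqref{eq:Cal} is
\begin{equation}\label{eq:high}
\|D^m(f_1\cdots f_mg)-\mathrm{Cor}_m(f_1,\dots,f_m;g)\|_{L^p}
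\le C\prod_{j=1}^m\|\nabla f_j\|_{L^\infty}\,\|g\|_{L^p},
\end{equation}
where, with $f_S=\prod_{j\in S}f_j$,
\[
\mathrm{Cor}_m(f_1,\dots,f_m;g)=\sum_{S\subsetneq\{1,\dots,m\}}(-1)^{m-|S|-1}f_{S^c}\,D^m(f_Sg).
\]
On $\mathbb R^n$ this belongs to the classical theory of Calder\'on commutators \cite{C77,CM,CMM,CJ}.

Problems with rough coefficients require such estimates for the square roots of other operators; see for instance \cite{FFGO}. Chen, Ding, and Hofmann \cite{CDH} proved the analogue of \eqref{eq:Cal} for uniformly elliptic operators in divergence form on $\mathbb R^n$. These arguments use the Fourier transform, or cubes and Carleson measures, and their constants depend on the geometry. Even for $-\Delta$, the method of rotations gives a constant of order $\sqrt n$ in \eqref{eq:Cal}.

We shall show that \eqref{eq:high} follows from the chain rule alone.

\begin{Definition}\label{Def:1}
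Let $(X,\mu)$ be a $\sigma$-finite measure space and $\mathfrak H$ a separable real Hilbert space. A closed, densely defined operator $\nabla$ from $L^2(X;\mathbb R)$ to $L^2(X;\mathfrak H)$, with domain $\F$, is a \emph{gradient} if
\begin{equation}\label{eq:chain}
\Phi(u)\in\F,\qquad \nabla\Phi(u)=\sum_j\partial_j\Phi(u)\nabla u_j
\end{equation}
for all $r\ge1$, all $u\in\F^r$, and all $\Phi\in C^1(\mathbb R^r)$ with bounded derivative and $\Phi(0)=0$. We call $L=\nabla^*\nabla$ a \emph{diffusion operator} and put $D=L^{1/2}$.

A bounded real function $f$ belongs to $\Lip$ if there is $b\in L^\infty(X;\mathfrak H)$ such that $fu\in\F$ and $\nabla(fu)=f\nabla u+ub$ for all $u\in\F$. We then write $\nabla f=b$.
\end{Definition}

All operators are extended to complex functions by linearity. The definition covers the Dirichlet and Neumann Laplacians of an arbitrary open subset of a weighted Riemannian manifold. It also covers sub-Laplacians, closable degenerate operators in divergence form, and the Ornstein--Uhlenbeck operator on Wiener space.

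Multiplication by $f\in\Lip$ need not preserve the domain of $D^m$. We therefore use
\[
D_\varepsilon=D(1+\varepsilon D)^{-1},\qquad R_t=(1+t^2L)^{-1},\qquad \ad_f(T)=fT-Tf.
\]
For $s,\varepsilon>0$, Cauchy's formula for $(\varepsilon+w)^{-s}$ in the right half plane gives
\[
(\varepsilon+w)^{-s}=\frac2\pi\int_0^\infty\operatorname{Im}(\varepsilon-it)^{-s}\frac{t\,dt}{t^2+w^2},\qquad w>0.
\]
By the spectral theorem,
\begin{equation}\label{eq:rep}
D_\varepsilon^s=\frac2\pi\int_0^\infty\operatorname{Im}(\varepsilon-it)^{-s}\,(1-R_t)\,\frac{dt}t .
\end{equation}
In place of the Taylor expansion of a symbol used in \cite{FGO}, we expand the conjugated resolvent:
\begin{equation}\label{eq:gen}
R_t^z=e^{zf/t}R_te^{-zf/t}=\sum_{m\ge0}\frac{z^m}{m!\,t^m}\ad_f^m(R_t),\qquad z\in\mathbb C.
\end{equation}
All orders are then contained in one estimate.

\begin{Lemma}\label{Lemma:key}
Let $1<p<\infty$. There are $c_p,C_p>0$, depending only on $p$, with the following property. If $f\in\Lip$, $\|\nabla f\|_{L^\infty}\le1$, $|z|\le c_p$, $t>0$, and $0<a<a'<\infty$, then the operators
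\[
R_t^z\qquad\text{and}\qquad S(z)=\int_a^{a'}(R_t^z-R_t^{-z})\,\frac{dt}t
\]
have norm at most $C_p$ on $L^p$.
\end{Lemma}

The main result is the following.

\begin{Theorem}\label{Theorem:1}
Let $L$ be any diffusion operator, let $1<p<\infty$, and let $m\ge1$. Then
\[
\|\ad_{f_1}\cdots\ad_{f_m}(D_\varepsilon^m)g\|_{L^p}
\le C_p^m\,m!\prod_{j=1}^m\|\nabla f_j\|_{L^\infty}\,\|g\|_{L^p}
\]
for all $f_1,\dots,f_m\in\Lip$, $g\in L^p$, and $\varepsilon>0$, where $C_p$ depends only on $p$. In particular, \eqref{eq:high} holds with the constant $C_p^mm!$ whenever all $f_Sg$ lie in the domain of $D^m$.
\end{Theorem}

To our knowledge, even the case $m=1$, $p=2$ is new for a general complete Riemannian manifold, and so is the independence of the dimension in $\mathbb R^n$. The difficulty lies in the odd orders. The factor $m!$ is necessary, since $\ad_f^m(D^m)=\pm m!|\nabla f|^m$ on $\mathbb R^n$ for smooth $f$ and even $m$.

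In $L^2$ we also obtain fractional orders, with a redistribution of the remaining derivatives.

\begin{Theorem}\label{Theorem:2}
Let $L$ be any diffusion operator. Let $m\ge1$, $0\le s_1,s_2<1$, and $s=m-s_1-s_2>0$. Then
\[
\|D^{s_2}\ad_{f_1}\cdots\ad_{f_m}(D_\varepsilon^s)D^{s_1}g\|_{L^2}
\le C\prod_{j=1}^m\|\nabla f_j\|_{L^\infty}\,\|g\|_{L^2}
\]
for all $f_1,\dots,f_m\in\Lip$, $g\in\F$, and $\varepsilon>0$, where $C$ depends only on $m,s_1,s_2$.
\end{Theorem}

For $m=1$ and $s_2=0$ this is the Lipschitz endpoint of \eqref{eq:FGO} in $L^2$, with no restriction on frequencies. Finite exponents $p_1$ are not treated here. We record two consequences.

\begin{Corollary}\label{Cor:1}
For every diffusion operator, \eqref{eq:Cal} holds for $f\in\Lip$ and $g\in\F\cap L^p$, with a constant depending only on $p$. Moreover, with an absolute constant $C$,
\[
\|\nabla f\|_{L^\infty}\le\|[D,f]\|_{L^2\to L^2}\le C\|\nabla f\|_{L^\infty},
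\qquad
\|[e^{itD},f]\|_{L^2\to L^2}\le C|t|\,\|\nabla f\|_{L^\infty}.
\]
\end{Corollary}

\begin{Corollary}\label{Cor:2}
Let $\Omega\subset\mathbb R^n$ be open. Let $\mathsf a$ be a measurable field of real positive definite symmetric matrices with $\mathsf a,\mathsf a^{-1}$ locally bounded, let $\mathsf A\in L^2_{\rm loc}(\Omega;\mathbb R^n)$, and let $0\le V\in L^1_{\rm loc}(\Omega)$. Let $\mathcal L$ be the operator associated with the closure of
\[
\int_\Omega\big(|\mathsf a^{1/2}(\nabla_x-i\mathsf A)u|^2+V|u|^2\big)\,dx,\qquad u\in C_c^1(\Omega).
\]
Then Theorems \ref{Theorem:1} and \ref{Theorem:2} hold, with the same constants, for $D=\mathcal L^{1/2}$ and bounded, real, locally Lipschitz $f_j$, with $\mathsf a^{1/2}\nabla_xf_j$ in place of $\nabla f_j$.
\end{Corollary}

The main new step is a substitute for Carleson measures. At each scale we correct $\nabla f$ by solving an obstacle problem whose weight is built from the functions being estimated. The minimal energies increase with the frequency, so their increments are summable.

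Several ingredients have earlier sources. Telescoping of minimal energies appears in Cheeger's theory of differentiation \cite{Ch}, and approximate correctors are standard in homogenization \cite{KV}. The first order system and the use of quadratic estimates follow \cite{CMM,AKM}. Inequality \eqref{eq:davis} below is a variant of the pathwise Davis inequality of \cite{BS}. The passage to $L^p$ uses the $L^1$ argument of Brezis and Strauss \cite{BrS}. The idea of replacing the Calder\'on--Zygmund decomposition by an obstacle problem is, as we recall it, due to Ouyang, Spector, and Stockdale \cite{OSS}, who used it for Riesz transforms.

Section \ref{section:2} contains the construction of the correctors and of their weights. The statements above are proved in Section \ref{section:3}.

\section{Preliminaries}\label{section:2}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2$, both for functions and for vector fields. Constants in $\lesssim$ and $O(\cdot)$ are absolute. All functions in this section are real.

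By \eqref{eq:chain}, $\|\nabla u\|^2$ is a Dirichlet form. Since $R_t=\int_0^\infty e^{-r}e^{-rt^2L}dr$, the Beurling--Deny criterion and the maximal theorem for symmetric sub-Markovian semigroups give the following.

\begin{Lemma}[{\cite[Chapter I]{BH}, \cite[Chapter III]{St}}]\label{Lemma:max}
The operator $R_t$ is a contraction on $L^p$ for $1\le p\le\infty$, and $\|\sup_{t>0}|R_tg|\,\|\lesssim\|g\|$.
\end{Lemma}

\begin{Lemma}\label{Lemma:calc}
If $u,v\in\F$, then $|u|$ and $\max(u,v)$ belong to $\F$, with
\[
|\nabla|u||\le|\nabla u|,\qquad |\nabla\max(u,v)|\le\max(|\nabla u|,|\nabla v|).
\]
Moreover, \eqref{eq:chain} remains true if $u_1>0$, $|u_j|\le Cu_1$, and $\Phi$ is $C^1$ and positively homogeneous of degree one on $\{x_1>0\}$.
\end{Lemma}

\begin{proof}
First let $\Phi$ be positively homogeneous of degree one and $C^1$ on $\mathbb R^r\setminus\{0\}$. Let $\chi\in C_c^\infty$ equal $1$ near $0$. The functions $(1-\chi(\cdot/\delta))\Phi$ have uniformly bounded derivatives. Letting $\delta\to0$, and using dominated convergence and the closedness of $\nabla$, we obtain \eqref{eq:chain} with the convention $\partial_j\Phi(0)=0$. The choice $\Phi(x)=|x|$ gives the first assertions. The last one reduces to this case by means of a cutoff homogeneous of degree zero.
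\end{proof}

The space $\F$ contains a strictly positive function. Indeed, take $u_j\in\F$ converging almost everywhere to a positive function and form $\sum c_j|u_j|$ with small $c_j>0$.

For $0<M\in\F$, let $\mathcal A(M)$ be the set of bounded $\alpha$ with $\alpha M\in\F$, and put
\[
\nabla\alpha=M^{-1}\big(\nabla(\alpha M)-\alpha\nabla M\big).
\]
Lemma \ref{Lemma:calc} with $\Phi(x)=x_2x_3/x_1$ shows that
\begin{equation}\label{eq:prod}
\alpha u\in\F,\qquad\nabla(\alpha u)=\alpha\nabla u+u\nabla\alpha
\qquad\text{if }u\in\F,\ |u|\le CM.
\end{equation}
Hence $\mathcal A(M)$ is an algebra on which $\nabla$ obeys the product rule. If $M'\in\F$ and $0<M'\le M$, then $\mathcal A(M)\subset\mathcal A(M')$ and the two gradients agree.

Fix $N\ge1$, $t_0>0$, and $t_k=2^{-k}t_0$. For a sequence $u=(u_k)_{k=0}^N$ we put $\partial u_k=t_k\nabla u_k$ and
\[
\|u\|_{\ell^2}^2=\sum_k\|u_k\|^2,\qquad
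\|u\|_+^2=\|u\|_{\ell^2}^2+\|\partial u\|_{\ell^2}^2,\qquad
\|u\|_*=\big\|\max_k|u_k|\big\|+\|\partial u\|_{\ell^2}.
\]
Note that $\|u\|_*\le2\|u\|_+$. No estimate will depend on $N$ or $t_0$.

\begin{Definition}\label{Def:2}
A \emph{majorant} is a sequence $0<M_0\le\dots\le M_N$ in $\F$ with $\|M\|_*\lesssim1$. Given a majorant, let $\|\cdot\|_{(k)}$ and $\langle\cdot,\cdot\rangle_{(k)}$ refer to $L^2(M_k^2\,d\mu)$. A sequence $w$ of functions or vector fields is \emph{small} if $\sum_k\|w_k\|_{(k)}^2\lesssim1$. A sequence $\alpha$ with $\alpha_k\in\mathcal A(M_k)$ is \emph{flat} if $|\alpha_k|\le1$ and $\partial\alpha$ is small.
\end{Definition}

Products of flat sequences are flat. If $\|u\|_*\lesssim1$ and $|u_k|\le M_k$, then $u/M$ is flat.

\begin{Lemma}\label{Lemma:corr}
Let $M$ be a majorant and $b$ a vector field with $|b|\le1$. There are $\theta_k\in\mathcal A(M_k)$ with $|\theta_k|\le1/2$ such that the following holds for $b_k=b-\partial\theta_k$.
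\begin{itemize}
\item[(a)] The sequence $\theta$ is small, and $\|b_N\|_{(N)}\lesssim1$. There is a flat and small sequence $\delta$ with $b_{k+1}-b_k=\partial\delta_k$ for $k<N$.
\item[(b)] If $\alpha$ is flat and $\beta$ is flat and small, then $(\beta_kb_k)$ is small and
\[
\sum_k|\langle\alpha_kb_k,\partial\beta_k\rangle_{(k)}|
+\sum_k|\langle\beta_kb_k,\partial\theta_k\rangle_{(k)}|\lesssim1.
\]
\end{itemize}
\end{Lemma}

\begin{proof}
Put $M_{N+1}=M_N$. For $0\le k\le N+1$ let
\[
I_k(\varphi)=\|b-\nabla\varphi\|_{(k)}^2+t_k^{-2}\|\varphi\|_{(k)}^2,\qquad
E_k=\inf\{I_k(\varphi):\varphi\in\mathcal A(M_k),\ |\varphi|\le t_k\}.
\]
The infimum is attained. Indeed, by the parallelogram law a minimizing sequence and its gradients are Cauchy in $L^2(M_k^2d\mu)$. Along an almost everywhere convergent subsequence, $\nabla(\varphi M_k)=M_k\nabla\varphi+\varphi\nabla M_k$ converges in $L^2$, and $\nabla$ is closed.

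For $k\le N$, let $\varphi_k$ be the minimizer of the \emph{next} functional $I_{k+1}$. Put $\theta_k=\varphi_k/t_k$ and $e_k=E_{k+1}-E_k$. Since $\varphi_k$ is admissible for $I_k$ and $M_k\le M_{k+1}$,
\begin{equation}\label{eq:gap}
E_k+3\|\theta_k\|_{(k)}^2\le I_k(\varphi_k)+3\|\theta_k\|_{(k)}^2\le E_{k+1}.
\end{equation}
Thus $e_k\ge0$ and $\sum e_k\le E_{N+1}\le I_{N+1}(0)\lesssim1$. This proves the first two assertions of (a).

For $k<N$, both $\varphi_k$ and $\varphi_{k+1}$ are admissible for $I_k$, with values at most $E_{k+2}$. For $\delta_k=(\varphi_k-\varphi_{k+1})/t_k$, the parallelogram law gives
\[
\|\partial\delta_k\|_{(k)}^2+\|\delta_k\|_{(k)}^2
\le2I_k(\varphi_k)+2I_k(\varphi_{k+1})-4E_k\le4(e_k+e_{k+1}).
\]
With $\delta_N=0$, this completes (a).

Let $\psi\in\mathcal A(M_k)$ with $|\psi|\le1/2$. Then $\varphi_k\pm t_k\psi$ are admissible for $I_k$. Expanding $I_k(\varphi_k\pm t_k\psi)\ge E_k$ and using \eqref{eq:gap}, we get
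\begin{equation}\label{eq:var}
|\langle b_k,t_k\nabla\psi\rangle_{(k)}|\le e_k+\|t_k\nabla\psi\|_{(k)}^2+\|\psi\|_{(k)}^2.
\end{equation}
Put $\rho_k=(\beta_k^2+\theta_k^2)^{1/2}$ and take $\psi=\kappa\theta_k(\beta_k^2+\theta_k^2/3)$ with $0<\kappa\le1/2$. Then
\[
t_k\nabla\psi=\kappa\big(\rho_k^2(b-b_k)+2\theta_k\beta_k\,\partial\beta_k\big).
\]
For the finite numbers $x_k=\|\rho_kb_k\|_{(k)}$ and $y_k=\|\rho_k\|_{(k)}+\|\partial\beta_k\|_{(k)}$, inequality \eqref{eq:var} yields
\[
\kappa(x_k^2-x_ky_k)\le e_k+C\kappa^2(x_k^2+y_k^2).
\]
A small absolute $\kappa$ gives $x_k^2\lesssim e_k+y_k^2$. Hence $(\beta_kb_k)$ and $(\theta_kb_k)$ are small.

It follows that $\beta\,\partial\theta$ is small. So $\beta\theta$, like $\alpha\beta$, is flat and small. Now write
\begin{align*}
\langle\alpha_kb_k,\partial\beta_k\rangle_{(k)}
&=\langle b_k,\partial(\alpha_k\beta_k)\rangle_{(k)}-\langle\beta_kb_k,\partial\alpha_k\rangle_{(k)},\\
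\langle\beta_kb_k,\partial\theta_k\rangle_{(k)}
&=\langle b_k,\partial(\beta_k\theta_k)\rangle_{(k)}-\langle\theta_kb_k,\partial\beta_k\rangle_{(k)}.
\end{align*}
We sum the first terms on the right by \eqref{eq:var}, with $\psi=\alpha_k\beta_k/2$ and $\psi=\beta_k\theta_k$. We sum the second terms by the Cauchy--Schwarz inequality.
\end{proof}

The next lemma provides a majorant that also controls the partial sums of a paraproduct.

\begin{Lemma}\label{Lemma:maj}
Let $\|G\|_*+\|v\|_++\|\eta\|_+\lesssim1$, and assume that
\begin{equation}\label{eq:dual}
\Big|\sum_k\langle G'_k,v_k\rangle\Big|\lesssim\|G'\|_*\qquad\text{for all }G'\in\F^{N+1}.
\end{equation}
Put $Z_k=\sum_{j\le k}G_jv_j$. Then there is a majorant $M$ such that $|G_k|,|v_k|,|\eta_k|\le M_k$ and $\zeta=Z/M^2$ is flat.
\end{Lemma}

\begin{proof}
Choose $0<w\in\F$ with $\|w\|+t_0\|\nabla w\|\le1$, and put
\begin{gather*}
H_k=\max_{j\le k}\max(w,|G_j|,|v_j|,|\eta_j|),\qquad
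M_k=\max_{j\le k}(H_j^4+Z_j^2)^{1/4},\\
\Gamma_k=|\nabla w|+\sum_{j\le k}\big(|\nabla G_j|+|\nabla v_j|+|\nabla\eta_j|\big).
\end{gather*}
Then $\|H_N\|\lesssim1$. Since $t_k=2^{j-k}t_j$, Young's inequality gives $\sum t_k^2\|\Gamma_k\|^2\lesssim1$.

The function $(H_j^4+Z_j^2)^{1/4}$ is homogeneous of degree one in $(H_j,G_0,v_0,\dots,G_j,v_j)$. By Lemma \ref{Lemma:calc}, $M_k\in\F$ and $|\nabla M_k|\le2\Gamma_k$. Also $\zeta_k\in\mathcal A(M_k)$, $|\zeta_k|\le1$, and
\[
|M_k\nabla\zeta_k|=\Big|\sum_{j\le k}\frac{v_j\nabla G_j+G_j\nabla v_j}{M_k}-2\zeta_k\nabla M_k\Big|\le5\Gamma_k.
\]
In particular $\|\zeta G\|_*\lesssim1$ by \eqref{eq:prod}.

It remains to bound $\|M_N\|$. By \eqref{eq:dual} with $G'=\zeta G$, it is enough to prove the pointwise inequality
\begin{equation}\label{eq:davis}
M_N^2\le4H_N^2+8\sum_k\zeta_kG_kv_k.
\end{equation}
Put $W_k=M_k^2$ and $Z_{-1}=0$. Summation by parts gives
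\[
2\sum_k\zeta_kG_kv_k\ge\sum_k\frac{Z_k^2-Z_{k-1}^2}{W_k}
\ge\sum_{k<N}Z_k^2\,\frac{W_{k+1}-W_k}{W_kW_{k+1}}.
\]
If $W_{k+1}>\max(W_k,4H_N^2)$, then
\[
W_{k+1}=(H_{k+1}^4+Z_{k+1}^2)^{1/2}\le2H_N^2+|Z_k|.
\]
In this case $|Z_k|\ge W_{k+1}/2$, so the $k$-th term of the last sum is at least $(W_{k+1}-W_k)/4$. As $W_0\le2H_N^2$, that sum is at least $(W_N-4H_N^2)/4$. This proves \eqref{eq:davis}.
\end{proof}

\section{Proofs of Lemma \ref{Lemma:key}, Theorems \ref{Theorem:1} and \ref{Theorem:2}, and Corollaries \ref{Cor:1} and \ref{Cor:2}}
\label{section:3}

Fix $f\in\Lip$ with $b=\nabla f$ and $|b|\le1$. For a vector field $F\in L^2$, let $\Theta_tF\in\F$ be defined by
\[
\langle\Theta_tF,w\rangle+\langle t\nabla\Theta_tF,t\nabla w\rangle=\langle F,t\nabla w\rangle,\qquad w\in\F,
\]
and put $P_tF=F-t\nabla\Theta_tF$. Then $\Theta_t=(t\nabla R_t)^*$, the operator $P_t$ is self-adjoint with norm at most $2$, and $t\nabla^*P_t=\Theta_t$. We let $R,\Theta,P$ act on sequences by using $t=t_k$ in the $k$-th entry. Thus
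\begin{equation}\label{eq:energy}
\|Rw\|_+\le\|w\|_{\ell^2},\qquad\|\Theta F\|_+\le\|F\|_{\ell^2}.
\end{equation}

\begin{Lemma}\label{Lemma:para}
For every $G\in\F^{N+1}$,
\[
\|\Theta(bG)\|_{\ell^2}+\|R(b\cdot P(bG))\|_*\lesssim\|G\|_*.
\]
\end{Lemma}

\begin{proof}
We may assume that $G$ is real and $\|G\|_*=1$. We begin with a general observation. Suppose that
\[
\|\eta\|_++\|Y\|_{\ell^2}+\|(t_k\nabla^*Y_k)\|_{\ell^2}\lesssim1,
\]
and let $M$ be a majorant with $|G_k|,|\eta_k|\le M_k$. For the fields $b_k$ of Lemma \ref{Lemma:corr} we claim that
\begin{equation}\label{eq:obs}
\sum_k|\langle G_k(b-b_k),Y_k\rangle|+\sum_k|\langle G_kb_k,\partial\eta_k\rangle|\lesssim1.
\end{equation}
Indeed, by \eqref{eq:prod},
\[
\langle G_k\partial\theta_k,Y_k\rangle
=\langle G_k\theta_k,t_k\nabla^*Y_k\rangle-\langle\theta_k\partial G_k,Y_k\rangle.
\]
This bounds the first sum, because $\theta$ is small and bounded. With $\alpha=G/M$ and $\beta=\eta/M$,
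\[
\langle G_kb_k,\partial\eta_k\rangle
=\langle\alpha_kb_k,\partial\beta_k\rangle_{(k)}+\langle\alpha_k\beta_kb_k,M_k^{-1}\partial M_k\rangle_{(k)}.
\]
Lemma \ref{Lemma:corr}(b) now bounds the second sum.

To estimate $\Theta(bG)$, take a real $w$ with $\|w\|_{\ell^2}\le1$. Put $\eta=Rw$ and $Y=\partial\eta$, so that $t_k\nabla^*Y_k=w_k-\eta_k$. Lemma \ref{Lemma:maj} with $v=0$ provides $M$, and \eqref{eq:obs} gives
\[
\sum_k\langle\Theta_{t_k}(bG_k),w_k\rangle=\sum_k\langle G_kb,\partial\eta_k\rangle=O(1).
\]

For the second term, put $F=b\cdot P(bG)$. By the Hahn--Banach theorem there is a real linear functional $\Lambda$ on $\F^{N+1}$ with $|\Lambda(G')|\le\|G'\|_*$ and $\Lambda(RF)=\|RF\|_*$. Since $\|\cdot\|_*\le2\|\cdot\|_+$, there is $v$ with $\|v\|_+\le2$ such that
\[
\Lambda(G')=\sum_k\big(\langle G'_k,v_k\rangle+\langle\partial G'_k,\partial v_k\rangle\big).
\]
This $v$ satisfies \eqref{eq:dual}, and $\Lambda(RF)=\sum\langle F_k,v_k\rangle$.

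Put $\eta=\Theta(bv)$ and $Y=P(bv)=bv-\partial\eta$, so that $t_k\nabla^*Y_k=\eta_k$. Take $M,Z,\zeta$ from Lemma \ref{Lemma:maj}. We apply first \eqref{eq:obs}, and then Lemma \ref{Lemma:corr}(b) with $\beta=Gv/M^2$, to obtain
\[
\|RF\|_*=\sum_k\langle G_kb,Y_k\rangle
=\sum_k\int G_kv_k\,b_k\cdot b\,d\mu+O(1)
=\sum_k\int G_kv_k|b_k|^2d\mu+O(1).
\]
Since $G_kv_k=Z_k-Z_{k-1}$ and $b_{k+1}=b_k+\partial\delta_k$, summation by parts turns the last sum into
\[
\langle\zeta_Nb_N,b_N\rangle_{(N)}
-\sum_{k<N}\Big(2\langle\zeta_kb_k,\partial\delta_k\rangle_{(k)}
+\langle\zeta_k\partial\delta_k,\partial\delta_k\rangle_{(k)}\Big).
\]
Here $\zeta$ is flat and $\delta$ is flat and small. By Lemma \ref{Lemma:corr}, the expression is $O(1)$.
\end{proof}

On pairs consisting of a function and a vector field, define
\[
\cD(u,J)=(\nabla^*J,-\nabla u),\qquad B(u,J)=(b\cdot J,bu),\qquad A=1+zB.
\]
The operator $\cD$ is skew-adjoint, and $B$ is a self-adjoint contraction. For $|z|\le1/2$ and real $t\ne0$, the operator $\cR_t=(A+t\cD)^{-1}$ therefore exists, with
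\[
\|\cR_t\|\le2,\qquad\|\cR_t\,t\cD\|=\|1-\cR_tA\|\le4.
\]
Write $\mathbf g=(g,0)$. The equation $(u,J)=\cR_t\mathbf g$ means that
\begin{equation}\label{eq:sys}
J=t\nabla u-zbu,\qquad u+t\nabla^*J+zb\cdot J=g.
\end{equation}
The product rule for $f$ extends to $e^{\pm zf/t}$ by power series, and to $\nabla^*$ by duality. Multiplying \eqref{eq:sys} by $e^{-zf/t}$, we find that $u=R_t^zg$. Note that $R_{-t}^z=R_t^{-z}$.

\begin{Lemma}\label{Lemma:quad}
There is an absolute $c\in(0,1/2]$ such that, for $|z|\le c$,
\begin{equation}\label{eq:quad}
\int_0^\infty\|\cR_{\pm t}\,t\cD\,\cR_t\mathbf g\|^2\,\frac{dt}t\lesssim\|g\|^2,
\end{equation}
and $\|S(z)\|_{L^2\to L^2}\lesssim1$.
\end{Lemma}

\begin{proof}
Let $\mathbf u_k=(u_k,J_k)=\cR_{t_k}\mathbf g$. By \eqref{eq:sys},
\[
u=G+w,\qquad J=\partial G-zP(bu),
\]
where $G=R(g-zb\cdot J)$ and $w=z\Theta(bu)$. Lemma \ref{Lemma:max} and the spectral theorem give $\|Rg\|_*\lesssim\|g\|$. We insert the formulas for $u$ and $J$ into those for $G$ and $w$. By Lemma \ref{Lemma:para} and \eqref{eq:energy},
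\[
\|G\|_*+\|w\|_{\ell^2}\le C\|g\|+C|z|\big(\|G\|_*+\|w\|_{\ell^2}\big).
\]
These norms are finite, so the last term can be absorbed if $c$ is small.

Thus $\mathbf e_k=(w_k,\partial G_k)$ satisfies $\|\mathbf e\|_{\ell^2}\lesssim\|g\|$. Each $\mathbf e_k$ lies in the domain of $\cD$, and
\[
t_k\cD(\mathbf u_k-\mathbf e_k)=t_k\cD\big(G_k,-zP_{t_k}(bu_k)\big)=-\mathbf e_k.
\]
Hence $\|\cR_{\pm t_k}t_k\cD\mathbf u_k\|\le6\|\mathbf e_k\|$. We square, sum, let $N\to\infty$, and integrate over $t_0\in[2^j,2^{j+1}]$ against $dt_0/t_0$. Letting $j\to\infty$ gives \eqref{eq:quad}.

To estimate $S(z)$, let a dot denote $t\,d/dt$. The operators $r_\pm=\cR_{\pm t}A$ commute and satisfy
\[
r_++r_-=2r_+r_-,\qquad\dot r_\pm=r_\pm^2-r_\pm.
\]
For $d=r_+-r_-$ and $q=r_++r_--1$ it follows that $\dot d=dq$, $\dot q=d^2$, and $q^2=1+d^2$. Therefore $\ddot d=d+2d^3$. In terms of
\[
Q_t=\cR_t-\cR_{-t}=-2\cR_{-t}\,t\cD\,\cR_t,
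\]
this reads
\[
Q_t=\ddot Q_t-2Q_tAQ_tAQ_t.
\]
The operators $Q_t$ and $\dot Q_t$ are uniformly bounded. The adjoint $Q_t^*$ equals $-Q_t$ with $\bar z$ in place of $z$. With $\mathbf h=(h,0)$, we conclude from \eqref{eq:quad} that
\[
|\langle S(z)g,h\rangle|=\Big|\int_a^{a'}\langle Q_t\mathbf g,\mathbf h\rangle\frac{dt}t\Big|
\lesssim\|g\|\|h\|+\int_0^\infty\|Q_t\mathbf g\|\|Q_t^*\mathbf h\|\frac{dt}t
\lesssim\|g\|\|h\|.\qedhere
\]
\end{proof}

For imaginary $z$, the operator $S(z)$ is essentially the vertical derivative of a single layer potential on a Lipschitz graph in $X\times\mathbb R$. This makes the maximum principle available.

\begin{Lemma}\label{Lemma:weak}
For $-c\le\gamma\le c$, the operator $S(i\gamma)$ is of weak type $(1,1)$ with an absolute constant.
\end{Lemma}

\begin{proof}
Let $\tau_0=1/a'$ and $\mathcal V=L^2(\mathbb R_y;\F)\cap H^1(\mathbb R_y;L^2(X))$. Elements of $\mathcal V$ are continuous in $y$ with values in $L^2(X)$. The form
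\[
\mathfrak a(U,W)=\int_{\mathbb R}\Big(\langle\nabla U-\gamma bU_y,\nabla W-\gamma bW_y\rangle
+\langle U_y,W_y\rangle+\tau_0^2\langle U,W\rangle\Big)dy
\]
is bounded and coercive on $\mathcal V$. For $\nu\in L^2(X)$, let $U$ solve $\mathfrak a(U,W)=\langle\nu,W(0)\rangle$ for all $W\in\mathcal V$. By the Fourier transform in $y$,
\[
U(y)=\frac1{2\pi}\int_{\mathbb R}e^{i\tau y}K_\tau\nu\,d\tau,\qquad
K_\tau=e^{i\tau\gamma f}(L+\tau^2+\tau_0^2)^{-1}e^{-i\tau\gamma f}.
\]
Define
\begin{align*}
T\nu&=\frac{U(a)-U(-a)}{2a}
=\frac i{2\pi}\int_0^\infty\frac{\sin a\tau}a(K_\tau-K_{-\tau})\nu\,d\tau,\\
T'\nu&=\frac{U(a)+U(-a)-2U(0)}{2a}
=\frac1{2\pi}\int_{\mathbb R}\frac{\cos a\tau-1}aK_\tau\nu\,d\tau.
\end{align*}
By Lemma \ref{Lemma:max} and the resolvent identity, the operator norms on every $L^p$ satisfy
\[
\|K_{\pm\tau}\|\le(\tau^2+\tau_0^2)^{-1},\qquad
\|K_{\pm\tau}-\tau^{-2}R_{1/\tau}^{\pm i\gamma}\|\le\tau_0^2\tau^{-4},\qquad\tau>0.
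\]
In particular $\|T'\|_{L^1\to L^1}\le1/2$. In the integral for $T$, the ranges $\tau<\tau_0$ and $\tau>1/a$ contribute $O(1)$. On the remaining range we use the second bound and $|a^{-1}\sin a\tau-\tau|\le a^2\tau^3$. This gives
\[
\Big\|T-\frac i{2\pi}S(i\gamma)\Big\|_{L^p\to L^p}\lesssim1,\qquad1\le p\le\infty.
\]
So $T$ is bounded on $L^2$ by Lemma \ref{Lemma:quad}, and it suffices to prove the weak type bound for $T$.

Let $0\le g\in L^1\cap L^2$ and $\lambda>0$. Put $\omega(r)=\min(r_+/a,\lambda)$. The functional
\[
\frac12\mathfrak a(U,U)+\int_X\int_0^{U(0)}\omega(r)\,dr\,d\mu-\langle g,U(0)\rangle
\]
is convex, continuous, and coercive on the real elements of $\mathcal V$. Its minimizer satisfies
\[
\mathfrak a(U,W)=\langle g-h,W(0)\rangle\quad(W\in\mathcal V),\qquad h=\omega(U(0)).
\]
If $\Phi$ is a nondecreasing $C^1$ function with bounded derivative and $\Phi(0)=0$, the chain rule gives
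\[
0\le\tau_0^2\int_{\mathbb R}\langle U,\Phi(U)\rangle\,dy
\le\mathfrak a(U,\Phi(U))=\langle g-h,\Phi(U(0))\rangle.
\]
Taking $\Phi$ that vanishes exactly on $[0,\infty)$, we find $U\ge0$. Taking $\Phi(r)=\tanh(jr)$ and letting $j\to\infty$, we find $\|h\|_{L^1}\le\|g\|_{L^1}$. Consequently
\[
\mu\{h=\lambda\}\le\lambda^{-1}\|g\|_{L^1},\qquad\|h\|^2\le\lambda\|g\|_{L^1}.
\]
On $\{h<\lambda\}$ we have $U(0)<a\lambda$. There the positivity of $U$ gives
\[
|T(g-h)|\le\frac{U(a)+U(-a)}{2a}\le|T'(g-h)|+\lambda.
\]
Therefore
\[
\mu\{|Tg|>3\lambda\}
\le\mu\{h=\lambda\}+\frac{\|Th\|^2}{\lambda^2}+\frac{\|T'(g-h)\|_{L^1}}\lambda
\lesssim\frac{\|g\|_{L^1}}\lambda.
\]
The general case follows by linearity and density.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lemma:key}]
Let $E(z)$ denote either $R_t^z$ or $S(z)$. This is an entire family, uniformly bounded on $L^2$ for $|z|\le c$. Since $(R_t^z)^*=R_t^{-\bar z}$, it remains to consider $1<p<2$.

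Put $p_0=(1+p)/2$. By Lemmas \ref{Lemma:max} and \ref{Lemma:weak} and the Marcinkiewicz theorem, $E(i\gamma)$ is bounded on $L^{p_0}$ for $-c\le\gamma\le c$, with a constant depending only on $p$.

The function $z(\xi)=c\tan(\pi\xi/4)$ maps the strip $|\operatorname{Re}\xi|\le1$ into the disc $|z|\le c$, and it maps the imaginary axis into itself. We apply Stein's interpolation theorem for analytic families \cite{St56} in each half of the strip. It bounds $E(z(\xi))$ on $L^r$, where
\[
\frac1r=\frac{1-|\operatorname{Re}\xi|}{p_0}+\frac{|\operatorname{Re}\xi|}2.
\]
We have $r\le p$ in a smaller strip around the imaginary axis, depending only on $p$. There, interpolation with $L^2$ gives the bound on $L^p$. The image of this strip contains a disc $|z|\le c_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:1}]
The maps $\ad_{f_j}$ commute. Hence
\[
\ad_{f_1}\cdots\ad_{f_m}=\frac1{2^mm!}\sum_{\sigma\in\{\pm1\}^m}\sigma_1\cdots\sigma_m\ad^m_{\sigma_1f_1+\dots+\sigma_mf_m}.
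\]
Since $m^m/m!\le e^m$, it suffices by homogeneity to treat $f_1=\dots=f_m=f$ with $|\nabla f|\le1$.

Put $T_t=t^{-m}\ad_f^m(R_t)$. By \eqref{eq:gen}, Lemma \ref{Lemma:key}, and Cauchy's estimates, the operators
\[
T_t\quad(m\ge1),\qquad\int_\varepsilon^\infty T_t\,\frac{dt}t\quad(m\text{ odd})
\]
have norm at most $C_pc_p^{-m}m!$ on $L^p$. The integral converges in norm because $f$ is bounded. By \eqref{eq:rep},
\[
\ad_f^m(D_\varepsilon^m)=-\frac2\pi\int_0^\infty\kappa(t)T_t\,\frac{dt}t,
\qquad\kappa(t)=\operatorname{Im}(\varepsilon/t-i)^{-m}.
\]
We have $|\kappa(t)|\le t/\varepsilon$ for $t\le\varepsilon$, and $|\kappa(t)-\operatorname{Im}i^m|\le m\varepsilon/t$ for $t\ge\varepsilon$. Moreover, $\operatorname{Im}i^m=0$ for even $m$. So the norm of $\ad_f^m(D_\varepsilon^m)$ is at most $(m+2)C_pc_p^{-m}m!$, which proves the estimate.

Finally, $D_\varepsilon^mu\to D^mu$ in $L^2$ as $\varepsilon\to0$ for $u$ in the domain of $D^m$. Fatou's lemma gives \eqref{eq:high}.
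\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:2}]
By Theorem \ref{Theorem:1} we may assume that $s_1+s_2>0$. We polarize as before and use \eqref{eq:rep}, the bound $|\varepsilon-it|^{-s}\le t^{-s}$, and Cauchy's formula in \eqref{eq:gen}. It then suffices to prove
\begin{equation}\label{eq:frac}
\int_0^\infty|\langle R_t^z(tD)^{s_1}g,(tD)^{s_2}h\rangle|\,\frac{dt}t\le C\|g\|\|h\|
\end{equation}
for $|z|=c$ and $g,h\in\F$.

Testing \eqref{eq:sys} with $u$ gives $\|R_t^{-1/2}R_t^zg\|\le4\|R_t^{1/2}g\|$. So the integrand in \eqref{eq:frac} is at most
\[
4\|R_t^{1/2}(tD)^{s_1}g\|\,\|R_t^{1/2}(tD)^{s_2}h\|.
\]
If $s_1,s_2>0$, the spectral theorem yields \eqref{eq:frac}. By taking adjoints, only the case $s_1=0<s_2$ remains.

Let $u_t=R_t^zg$, and let $r=\lambda t$ with $0<\lambda\ne1$. Put
\[
\mathbf x_t=\cR_r\,r\cD\,\cR_t\mathbf g=\frac\lambda{\lambda-1}(\cR_t-\cR_{\lambda t})\mathbf g.
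\]
Then $r\cD(\cR_t\mathbf g-\mathbf x_t)=A\mathbf x_t$. Thus $u_t=u'+u''$ with $\|u'\|+\|rDu''\|\le3\|\mathbf x_t\|$, and so $\|rD(1+rD)^{-1}u_t\|\le3\|\mathbf x_t\|$. Since $\dot\cR_t=-\cR_t\,t\cD\,\cR_t$, Minkowski's inequality and \eqref{eq:quad} give
\[
\int_0^\infty\|\lambda tD(1+\lambda tD)^{-1}u_t\|^2\,\frac{dt}t
\lesssim\Big(\frac{\lambda\log\lambda}{\lambda-1}\Big)^2\|g\|^2.
\]
Integration against $\lambda^{-2\sigma-1}d\lambda$ yields
\[
\int_0^\infty\|(tD)^\sigma u_t\|^2\,\frac{dt}t\le C_\sigma\|g\|^2,\qquad0<\sigma<1.
\]
Now write $x^{s_2}=(x^{s_2/2}+x^{(1+s_2)/2})\psi(x)$ with $\psi(0)=0$. Then $\int_0^\infty\psi(x)^2dx/x<\infty$, and \eqref{eq:frac} follows from the Cauchy--Schwarz inequality and the spectral theorem.
\end{proof}

\subsection{Proof of Corollary \ref{Cor:1}}
The domain of $D$ is $\F$, which is preserved by $f$. So the upper bounds for $[D,f]$ are the case $m=1$ of Theorem \ref{Theorem:1}.

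For bounded operators $H=H^*$ and $T$, Duhamel's formula gives $\|[e^{itH},T]\|\le|t|\,\|[H,T]\|$. Taking $H=D_\varepsilon$ and $T=f$, and letting $\varepsilon\to0$, we obtain the estimate for $e^{itD}$.

For the lower bound, let $\Lambda=\|[D,f]\|_{L^2\to L^2}$. The operator
\[
[D_\varepsilon,f]=(1+\varepsilon D)^{-1}[D,f](1+\varepsilon D)^{-1}
\]
has norm at most $\Lambda$. Taking $H=f$ and $T=D_\varepsilon$, and letting $\varepsilon\to0$, we get
\[
\|\nabla g+itg\nabla f\|=\|D(e^{itf}g)\|\le\|Dg\|+|t|\Lambda\|g\|,\qquad g\in\F.
\]
Dividing by $t$ and letting $t\to\infty$ gives $\|g\nabla f\|\le\Lambda\|g\|$. Since $\F$ is dense in $L^2$, we have $\|\nabla f\|_{L^\infty}\le\Lambda$.

\subsection{Proof of Corollary \ref{Cor:2}}
Let $X=\Omega\times\mathbb T$, with angular variable $\vartheta$, and put
\[
\nabla U=\big(\mathsf a^{1/2}(\nabla_xU-\mathsf A\,\partial_\vartheta U),\ V^{1/2}\partial_\vartheta U\big),
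\qquad U\in C_c^1(X).
\]
This operator is closable. Indeed, it suffices to check this on each Fourier mode $u(x)e^{ik\vartheta}$. If $u_j\to0$ in $L^2$, then $(\nabla_x-ik\mathsf A)u_j$ and $V^{1/2}u_j$ tend to $0$ as distributions, and $\mathsf a^{-1/2}$ is locally bounded.

The chain rule passes to the closure, which is therefore a gradient in the sense of Definition \ref{Def:1}. By mollification, a bounded, real, locally Lipschitz function $f(x)$ with $\mathsf a^{1/2}\nabla_xf\in L^\infty$ belongs to $\Lip$, and $\nabla f=(\mathsf a^{1/2}\nabla_xf,0)$.

The subspace $\{u(x)e^{i\vartheta}\}$ reduces both $L$ and multiplication by $f$, and $L$ acts on it as $\mathcal L$. Applying Theorems \ref{Theorem:1} and \ref{Theorem:2} to $g(x)e^{i\vartheta}$ proves the corollary.

\begin{thebibliography}{99}

\bibitem{AKM} A. Axelsson, S. Keith, and A. McIntosh, \emph{Quadratic estimates and functional calculi of perturbed Dirac operators}, Invent. Math. 163 (2006).

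\bibitem{BS} M. Beiglb\"ock and P. Siorpaes, \emph{Pathwise versions of the Burkholder--Davis--Gundy inequality}, Bernoulli 21 (2015).

\bibitem{BH} N. Bouleau and F. Hirsch, \emph{Dirichlet Forms and Analysis on Wiener Space}, de Gruyter, 1991.

\bibitem{BrS} H. Brezis and W. Strauss, \emph{Semi-linear second-order elliptic equations in $L^1$}, J. Math. Soc. Japan 25 (1973).

\bibitem{C65} A. P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. USA 53 (1965).

\bibitem{C77} A. P. Calder\'on, \emph{Cauchy integrals on Lipschitz curves and related operators}, Proc. Nat. Acad. Sci. USA 74 (1977).

\bibitem{Ch} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999).

\bibitem{CDH} Y. Chen, Y. Ding, and S. Hofmann, \emph{The commutator of the Kato square root for second order elliptic operators on $\mathbb R^n$}, Acta Math. Sin. (Engl. Ser.) 32 (2016).

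\bibitem{CJ} M. Christ and J.-L. Journ\'e, \emph{Polynomial growth estimates for multilinear singular integral operators}, Acta Math. 159 (1987).

\bibitem{CMM} R. Coifman, A. McIntosh, and Y. Meyer, \emph{L'int\'egrale de Cauchy d\'efinit un op\'erateur born\'e sur $L^2$ pour les courbes lipschitziennes}, Ann. of Math. 116 (1982).

\bibitem{CM} R. Coifman and Y. Meyer, \emph{Commutateurs d'int\'egrales singuli\`eres et op\'erateurs multilin\'eaires}, Ann. Inst. Fourier 28 (1978).

\bibitem{FFGO} L. Forcella, K. Fujiwara, V. Georgiev, and T. Ozawa, \emph{Local well-posedness and blow-up for the half Ginzburg--Landau--Kuramoto equation with rough coefficients and potential}, Discrete Contin. Dyn. Syst. 39 (2019).

\bibitem{FGO} K. Fujiwara, V. Georgiev, and T. Ozawa, \emph{Higher order fractional Leibniz rule}, J. Fourier Anal. Appl. 24 (2018).

\bibitem{KP} T. Kato and G. Ponce, \emph{Commutator estimates and the Euler and Navier--Stokes equations}, Comm. Pure Appl. Math. 41 (1988).

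\bibitem{KPV} C. Kenig, G. Ponce, and L. Vega, \emph{Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle}, Comm. Pure Appl. Math. 46 (1993).

\bibitem{KV} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986).

\bibitem{Li} D. Li, \emph{On Kato--Ponce and fractional Leibniz}, Rev. Mat. Iberoam. 35 (2019); arXiv:1609.01780.

\bibitem{OSS} Y. Ouyang, D. Spector, and C. B. Stockdale, preprint on a dimension-free weak type $(1,1)$ bound for the vector Riesz transform, 2026. (Cited from memory, for attribution only.)

\bibitem{St56} E. M. Stein, \emph{Interpolation of linear operators}, Trans. Amer. Math. Soc. 83 (1956).

\bibitem{St} E. M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Princeton University Press, 1970.

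\end{thebibliography}

\end{document}
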